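\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Graph Isomorphism for unit disk graphs in all normed planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Neuen proved that isomorphism of unit square graphs can be tested in polynomial time.
We extend this theorem from the square to every convex body in the plane.
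In particular, the Graph Isomorphism Problem for unit disk graphs can be solved in polynomial time, which answers a question of Clark, Colbourn and Johnson from 1990.
One algorithm works for all bodies, and it needs neither the body nor a geometric representation.
It uses group theory to split the vertex set along small eigenspaces.
When no small eigenspace is left, the geometry forces the graph to decompose into interchangeable parts.
The result is best possible with respect to the dimension: for every norm in dimension at least three, the isomorphism problem for unit ball graphs is GI-complete.
\end{abstract}

\section{Introduction}

No polynomial time algorithm is known for the Graph Isomorphism Problem.
Babai \cite{Bab16} gave a quasipolynomial algorithm, and a recent preprint reports the bound $n^{O(\log n)}$ \cite{HJ26}.
For intersection graphs of geometric objects the complexity depends strongly on the objects.
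Interval graphs admit a linear time test \cite{LB79}, whereas rectangle graphs are GI-complete, that is, as hard as general graphs (see the survey \cite{Ueh14}).

Unit disk graphs, the intersection graphs of equal disks in the plane, lie between these extremes.
Clark, Colbourn and Johnson \cite{CCJ90} asked for the complexity of recognizing them and of testing their isomorphism.
Recognition is NP-hard \cite{BK98}, so an isomorphism test cannot be expected to compute a representation.
Neuen \cite{Neu16} overcame the same difficulty for axis-parallel unit squares and obtained a polynomial time test.
He also explained why his method does not carry over to disks: there, large symmetric groups need not come from cliques.
The complement of a perfect matching is an example.
To our knowledge the problem for unit disk graphs has remained open, with no bound better than the general one.
The same holds for Neuen's question about unit cubes in higher dimensions.

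In this work we settle both questions, and we do so for all norms.
The \emph{unit ball graphs} of a normed space are the graphs on finite point sets in which two points are adjacent if their distance is at most one.
We prove that a single deterministic polynomial time algorithm decides isomorphism for the unit ball graphs of all normed planes (Theorem~\ref{thm:main}).
The maximum norm gives Neuen's theorem and the Euclidean norm gives unit disk graphs.
In every normed space of dimension at least three the problem is GI-complete (Theorem~\ref{thm:hard}).

The algorithm maintains a partition of the vertices into cells, together with a group with bounded non-abelian composition factors that acts on the cells.
If the adjacency algebra of a cell has a non-trivial isotypic component of bounded dimension, we split the cell along it.
By Jordan's theorem the group remains tractable.
This step takes care of all cyclic symmetries without identifying them geometrically.
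If it does not apply, any two cells are almost completely joined or almost not joined at all.
Let $F$ be the graph of the exceptional pairs.
Our main structural result is that the components of $F$ come in families of interchangeable copies.
We keep one copy from each family and continue.

The framework of a canonical partition controlled by Luks' method \cite{Luks82} is taken from \cite{Neu16}; see also the $t$-CR-bounded graphs, due to Ponomarenko, in \cite{Neu20}.
Our linear orders on cells play the role of the diagonal orders in \cite{Neu16}.
Small eigenspaces were used for isomorphism testing in \cite{BGM82,EP99}, and the derivation of mixing from their absence follows Gowers \cite{Gow08}.
Complementing edges between color classes in order to disconnect a graph appears in \cite{Sch17,GN19}.
The matrices of Section~\ref{sec:matrices} were studied in connection with the Bruhat order \cite{BD07}.
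The facts in Section~\ref{sec:basic} are elementary and of a familiar kind (cf.\ \cite{MSW01}, and \cite{AZ18} for unit disk graphs), and we prove them in the form we need.

After the preliminaries, Section~\ref{sec:basic} collects the geometric tools.
Section~\ref{sec:local} describes the edges between two cells, and Section~\ref{sec:clusters} treats the almost complete parts of the graph.
Section~\ref{sec:global} contains the decomposition and the algorithm.
Section~\ref{sec:hard} deals with higher dimensions, and Section~\ref{sec:discussion} lists open problems.

\section{Preliminaries}

\subsection{Graphs}

Graphs are finite, simple and undirected.
They may carry vertex colors, which isomorphisms have to preserve.
A \emph{realization} of $G$ in a normed space is a map $f$ on $V(G)$ such that distinct vertices $v,w$ are adjacent if and only if $\|f(v)-f(w)\|\le 1$.
A \emph{unit ball graph} of the space is a graph with a realization.
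Two translates $K+v$ and $K+w$ of a convex body $K$ intersect if and only if $v-w\in K-K$, and $K-K$ is the unit ball of a norm.
So intersection graphs of translates of $K$ are unit ball graphs.

Throughout we use the constants
\[
 \eps=10^{-4},\qquad m=10\,(2/\eps)^{8}.
\]

\subsection{Coherent Configurations}

A \emph{coherent configuration} on a graph $G$ with vertex set $V$ is a partition of $V\times V$ into \emph{classes} with the following properties.
The diagonal and the edge relation are unions of classes.
The transpose of a class is a class.
For classes $R,S,T$, the number of $z$ with $(x,z)\in S$ and $(z,y)\in T$ is the same for all $(x,y)\in R$.
The $2$-dimensional Weisfeiler-Leman algorithm computes such a partition by repeatedly splitting classes according to these numbers.
We refer to \cite{CP19} for background.

The diagonal classes partition $V$ into \emph{cells}.
A relation is \emph{definable} if it is a union of classes.
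Definable relations are closed under Boolean operations, transposition, composition and restriction to a pair of cells.
A definable relation $R\subseteq X\times Y$ between two cells is biregular.
In particular, if $R$ is non-empty then $R(x)=\{y\mid (x,y)\in R\}$ is non-empty for every $x\in X$.
The \emph{density} of $R$ is $|R|/(|X||Y|)$.

For a cell $X$, the complex $X\times X$ matrices that are constant on classes form the \emph{adjacency algebra} $\mathcal{A}_X$.
It is closed under conjugate transposition.
Hence $\C^X$ is the orthogonal sum of its isotypic components as an $\mathcal{A}_X$-module, and the orthogonal projection $\Pi_W$ onto a component $W$ belongs to $\mathcal{A}_X$.
The constant vectors form one such component.

\begin{definition}
An isotypic component is \emph{small} if it is not the space of constant vectors and has dimension at most $m^2$.
A coherent configuration is \emph{quasirandom} if no cell has a small component.
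\end{definition}

\begin{lemma}\label{la:mixing}
Let $X,Y$ be cells of a quasirandom configuration.
\begin{enumerate}
\item A definable equivalence relation on $X$ has one class or more than $m$ classes, and all classes have the same size.
\item Let $R\subseteq X\times Y$ be definable of density $p$, let $S\subseteq Y$ and $\eta>0$.
Then at most $|X|/(m\eta^2)$ vertices $x\in X$ satisfy $\bigl||R(x)\cap S|-p|S|\bigr|\ge\eta|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix in $\mathcal{A}_X$ is determined by any one of its columns, so the regular module embeds into $\C^X$.
Thus a simple module of dimension $\nu$ occurs in $\C^X$ with multiplicity $\mu\ge\nu$.
For the non-constant components we have $\mu\nu>m^2$ and hence $\mu>m$.
It follows that every eigenvalue of a Hermitian matrix in $\mathcal{A}_X$, restricted to the vectors orthogonal to the constants, has multiplicity greater than $m$.

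The classes of a definable equivalence relation have equal size by regularity.
If there are $k\ge2$ classes, this size is an eigenvalue of multiplicity $k-1$ on these vectors.
This proves the first statement.
For the second, let $A$ be the matrix of $R$ with $p$ subtracted from every entry.
Then $AA^{T}\in\mathcal{A}_X$ is positive semidefinite, annihilates the constants and has trace at most $|X||Y|$.
So its eigenvalues are at most $|X||Y|/m$, and $\sum_x(|R(x)\cap S|-p|S|)^2\le|X||Y|^2/m$.
\end{proof}

\subsection{Group Theory}

Let $\Gamma_d$ be the class of finite groups whose non-abelian composition factors embed into $S_d$.
It is closed under subgroups, quotients and extensions.
Jordan's theorem (see \cite[\S36]{CR62}) states that a finite subgroup of $\mathrm{GL}_k(\C)$ has an abelian normal subgroup whose index is bounded in terms of $k$.
So we may fix a constant $d$ such that all finite subgroups of $\mathrm{GL}_{m^2}(\C)$ belong to $\Gamma_d$.

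A \emph{$\Gamma_d$-coset} from $\Omega$ to $\Omega'$ is either empty or a set $\Delta\sigma$, where $\sigma\colon\Omega\to\Omega'$ is a bijection and $\Delta\le\Sym(\Omega)$ belongs to $\Gamma_d$.
It is given by $\sigma$ and generators of $\Delta$.

\begin{proposition}[Miller \cite{Mil83}]\label{prop:miller}
Given hypergraphs on $\Omega$ and $\Omega'$ and a $\Gamma_d$-coset $C$ from $\Omega$ to $\Omega'$, the coset of all hypergraph isomorphisms in $C$ can be computed in polynomial time.
\end{proposition}

For the class $\Gamma_d$ as defined here, this relies on the bound of \cite{BCP82} for primitive groups.
It is stated for groups in \cite[Section~2.3]{Neu16}, and the version for cosets follows by letting $\Delta\wr S_2$ act on the disjoint union.

We apply the proposition to sets of \emph{signatures}, by which we mean functions on $\Omega\cup\Omega^2$ with values in a finite set of labels.
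A signature is a hyperedge on $(\Omega\cup\Omega^2)\times\{\text{labels}\}$.
So we can restrict $C$ to the bijections that map one given set of signatures onto another.
The induced bijections between the two sets of signatures again form a $\Gamma_d$-coset.

\section{Basic Properties}\label{sec:basic}

Fix a normed plane and a realization of a graph $G$ in it.
We identify vertices with points.
We write $|pq|=\|p-q\|$, denote by $B(p)$ the closed unit ball around $p$, and write $p\sim q$ if $|pq|\le1$.
After shrinking the realization slightly, every small perturbation of it is again a realization.
So we assume \emph{general position}: the vertices are distinct points, and no two segments between vertices are parallel or have the same length.

If two segments $pq$ and $rs$ meet, the triangle inequality at a common point gives
\begin{equation}\label{eq:quad}
 |pr|+|qs|\le|pq|+|rs|.
\end{equation}
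The \emph{wedge at $p$ spanned by $q$ and $s$} is the set $p+\cone(q-p,s-p)$.
The first three lemmas concern arbitrary points.

\begin{lemma}\label{la:wedge}
Suppose $p\sim q$, $q\sim s$, $p\sim r$ and $|ps|\ge1$.
If $r$ lies in the wedge at $p$ spanned by $q$ and $s$, then $q\sim r$.
\end{lemma}

\begin{proof}
Either $r$ lies in the triangle $pqs\subseteq B(q)$, or the segments $pr$ and $qs$ meet.
In the second case $|ps|+|qr|\le2$ by \eqref{eq:quad}.
\end{proof}

\begin{lemma}\label{la:sector}
Let $\|z_1\|,\|z_2\|>1$ and $z_1\sim z_2$.
Then $a\sim b$ for all $a,b\in B(0)\cap\cone(z_1,z_2)$.
\end{lemma}

\begin{proof}
We may assume that $\|z_1\|\le\|z_2\|$, that $a,b\ne0$ and that $a\in\cone(z_1,b)$.
Divide $z_1$ and $z_2$ by $\|z_1\|$ to obtain $z$ and $z'$, and let $\hat b=b/\|b\|$.
Lemma~\ref{la:wedge} with $(p,q,s,r)=(0,z,z',\hat b)$ gives $z\sim\hat b$.
With $(p,q,s,r)=(0,\hat b,z,a)$ it gives $\hat b\sim a$.
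So $B(a)$ contains $0$ and $\hat b$, and hence $b$.
\end{proof}

\begin{lemma}\label{la:chord}
Suppose the segments $pq$ and $rs$ cross, and $B(z)$ contains $r$ and $s$ but neither $p$ nor $q$.
Then one of $r,s$ lies in every unit ball that contains $p$ and $q$.
\end{lemma}

\begin{proof}
Let the line $L$ through $p$ and $q$ be horizontal, with $r$ above and $s$ below it.
The chord $B(z)\cap L$ lies strictly inside $pq$.
Suppose that $B(c)$ and $B(c')$ contain $p$ and $q$, with $r\notin B(c)$ and $s\notin B(c')$.

The set $B(z)\setminus B(c)$ is connected.
Indeed, it meets every chord of $B(z)$ parallel to $z-c$ in an interval containing the front end of the chord, and these front ends form an arc.
This set misses $L$ and contains $r$, so it lies above $L$.
If $z$ were lower than $c$, the set would contain the lowest points of $B(z)$, which lie below $L$.
So $z$ is at least as high as $c$.
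By symmetry $z$ is at most as high as $c'$.

The length of $B(x)\cap L$ is a concave function of the height of $x$ on the interval where this chord is non-empty.
For $x=c$ and $x=c'$ the chord contains $pq$.
So $B(z)\cap L$ is at least as long as $pq$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:four}
\begin{enumerate}
\item Among four vertices, some subset is not cut out by any unit ball.
\item The two non-edges of an induced $4$-cycle cross.
\end{enumerate}
\end{corollary}

\begin{proof}
If one of four vertices lies in the triangle of the others, no ball contains exactly those three.
Otherwise the vertices form a convex quadrilateral, and by Lemma~\ref{la:chord} the two diagonals cannot both be cut out.

In an induced $4$-cycle, the ball around the non-neighbor of a vertex contains exactly the other three vertices.
So the vertices are in convex position.
By \eqref{eq:quad} the diagonals cannot be two edges.
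\end{proof}

Let $P$ and $Q$ be sets of vertices.
A \emph{switch} is a tuple $(a,a',b,b')$ with $a,a'\in P$ and $b,b'\in Q$ such that $a\sim b$, $a'\sim b'$, $a\not\sim b'$ and $a'\not\sim b$.
Two sets are \emph{separated} if their convex hulls are disjoint.

\begin{lemma}\label{la:switch}
Let $P$ and $Q$ be separated cliques.
Order $P$ counterclockwise as seen from a vertex $q\in Q$, and order $Q$ clockwise as seen from a vertex $p\in P$.
Then for every switch $(a,a',b,b')$ the line $aa'$ misses $\conv Q$, and $a<a'$ if and only if $b<b'$.
\end{lemma}

\begin{proof}
The segment $aa'$ misses $\conv Q$ by assumption.
The ball $B(b)$ contains $\conv(Q\cup\{a\})$ but not $a'$, so the ray beyond $a'$ misses $\conv Q$.
The ball $B(b')$ handles the ray beyond $a$.
In the same way the line $bb'$ misses $\conv P$.
By Corollary~\ref{cor:four}, the points $a,a',b',b$ form a convex quadrilateral in this order.
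So the triples $(a,a',q)$, $(a,a',b')$, $(b',b,a)$ and $(b',b,p)$ all have the same orientation.
\end{proof}

\section{Local Structure}\label{sec:local}

\subsection{Monotone matrices}\label{sec:matrices}

A $0/1$ matrix with ordered rows and columns is \emph{monotone} if it has no submatrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
Lemma~\ref{la:switch} says that the adjacency matrix between two separated cliques is monotone.
Monotonicity is preserved by transposing, by reversing both orders, and by complementing all entries while reversing the columns.

The \emph{profile} of a row is the multiset of its inner products with all rows, itself included.
A matrix is \emph{uniform} if all rows have the same profile and all columns have the same sum.
Then all rows have the same sum as well.
The matrix of a definable relation between two cells is uniform.

\begin{lemma}\label{la:matrix}
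A monotone uniform matrix is determined by its dimensions and its profile.
If it is non-zero and at most half of its entries are ones, then it is block diagonal with at least two identical blocks, each of which is connected as a bipartite graph.
\end{lemma}

\begin{proof}
We view rows as sets of columns and use induction on the number of rows.
Constant matrices are trivial.
After complementing and reversing the columns if necessary, we may assume that the matrix is non-zero and at most half of its entries are ones.

The first row is an initial segment of the columns.
Otherwise it has a zero before a one, and as the two columns have equal sums, a later row completes a forbidden submatrix.
Likewise the last row is a final segment, so the first and the last row are disjoint.

Let $a<b<c$ be rows and let $y\in a\cap c$.
We claim that $b$ meets $a$.
If not, then $y\notin b$, and equality of the row sums gives some $y'\in b\setminus c$.
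Monotonicity for the rows $a,b$ yields $y<y'$, and for the rows $b,c$ it yields $y'<y$.
This proves the claim.
By symmetry $b$ meets $c$.

Every row meets the same number $s$ of rows.
By the claim, the rows meeting the first row are the first $s$ rows, and they meet each other.
So they meet no other row.
Repeating this argument splits the rows into at least two intervals of length $s$ with pairwise disjoint sets of columns.
By monotonicity these sets of columns appear in the same order.
So the matrix is block diagonal with connected blocks.
Each block is monotone and uniform, and its profile is the original one with the zeros removed.
Its number of columns is determined by the row and column sums.
By induction the blocks are identical and determined by the given data.
\end{proof}

\subsection{Links}

From now until the end of Section~\ref{sec:decomposition} we fix a quasirandom coherent configuration on $G$ and make the following assumption.
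\begin{equation}\label{eq:star}
\parbox{0.8\linewidth}{Either $G$ is connected and some cell is a singleton, or every cell has diameter at most $2$ in the norm.}
\end{equation}
A pair $(X,Y)$ of cells, possibly equal, has \emph{type dense} if the relation $\sim$ has density at least $1-\eps$ on $X\times Y$.
It has \emph{type sparse} if this density is at most $\eps$.

\begin{lemma}\label{la:density}
Every pair of cells is sparse or dense.
For every cell $X$, the pair $(X,X)$ is dense and $X$ has diameter at most $2$.
\end{lemma}

\begin{proof}
Suppose the density on $X\times Y$ lies between $\eps$ and $1-\eps$.
We choose $x_1,\dots,x_4\in X$ one after the other so that $B(x_1),\dots,B(x_i)$ divide $Y$ into $2^i$ parts, each of size at least $(\eps/2)^i|Y|$.
In each step we apply Lemma~\ref{la:mixing} with $\eta=(\eps/2)^4$ to the at most eight current parts.
Each part excludes at most a tenth of $X$, so the choice is possible.
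But then balls around vertices of $Y$ cut out every subset of $\{x_1,\dots,x_4\}$, which contradicts Corollary~\ref{cor:four}.

Now let $X$ have diameter at most $4$.
By comparing areas, at most $17^2$ points of $X$ have pairwise distances greater than $1/2$.
So $X$ is a union of at most $289$ cliques, and $\sim$ has density at least $1/289>\eps$ on $X\times X$.
Thus $(X,X)$ is dense.
Any two vertices of $X$ then have a common neighbor under $\sim$, so $X$ has diameter at most $2$.
If an edge joins $X$ to a cell $Y$, then every vertex of $Y$ has a neighbor in $X$, and $Y$ has diameter at most $4$.
By \eqref{eq:star} this argument reaches every cell.
\end{proof}

\begin{definition}
The graph $F$ on $V(G)$ consists of the edges of $G$ in sparse pairs of cells and the non-edges of $G$ in dense pairs of cells.
A pair of cells, possibly equal, is a \emph{link} if an edge of $F$ joins them.
A \emph{bundle} is a connected component of the graph formed by the cells and the links.
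\end{definition}

The graph $F$ is definable, and every vertex has at most $\eps|Y|$ neighbors of $F$ in a cell $Y$.
A cell that occurs in a link is not a singleton, so it has more than $m$ vertices.
By biregularity, every component of $F$ meets all cells of one bundle and no other cells.

Two vertices are \emph{unrelated} if they are distinct and not adjacent in $F$.
Unrelated vertices are adjacent in $G$ exactly if their cells form a dense pair.
We often choose a tuple of at most four vertices in non-singleton cells, each new entry being joined to an earlier one by a prescribed non-empty definable relation.
Such a tuple can be chosen \emph{generically}, meaning that all its entries are unrelated to all of up to $20$ given vertices.
Indeed, if all choices are made uniformly at random, then by biregularity every entry is uniformly distributed in its cell.
So the probability of failure is at most $80(\eps+1/m)<1/2$.

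\begin{lemma}\label{la:sparse}
The two cells of a sparse link are separated.
\end{lemma}

\begin{proof}
Suppose the hulls of the cells $X$ and $Z$ of a sparse link meet.
Then a vertex of one cell lies in a triangle of the other, or a segment of $X$ crosses a segment of $Z$.
Choose $x_0\in X$ and $z_0\in Z$ generically with respect to these four vertices.
Among the four, $B(x_0)$ contains exactly those in $X$ and $B(z_0)$ exactly those in $Z$.
This contradicts the convexity of balls or Lemma~\ref{la:chord}.
\end{proof}

\subsection{Orders on cells}

A cell may be linked to many cells, and each link orders it in its own way.
We show that these orders agree when the cells involved are separated cliques.

\begin{lemma}\label{la:order}
Let $\mathcal{B}$ be a bundle in which all cells are cliques and the two cells of each link are separated.
Then the cells of $\mathcal{B}$ can be linearly ordered so that, for every link $(X,Y)$, the matrix of $F$ on $X\times Y$ is monotone, possibly after reversing the order of $Y$.
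\end{lemma}

\begin{proof}
Fix a cell $X$, and let $Y$ be linked to $X$.
Two vertices of $X$ are \emph{$Y$-twins} if they have the same neighbors in $Y$.
A class of $Y$-twins has a common $F$-neighbor, so it has at most $\eps|X|$ elements.
Two vertices that are not $Y$-twins extend to a switch, since they have equally many neighbors in $Y$.
By Lemma~\ref{la:switch}, their angular order is the same from all points of $\conv Y$.
We denote it by $<_Y$.
In a monotone matrix with equal row sums, equal rows are consecutive.
So $<_Y$ is a linear order on the classes of $Y$-twins.

\medskip\noindent\textit{Claim 1:} If $a<_Yb<_Yc$, then $ac$ is the longest side of the triangle $abc$.

\smallskip
Take a switch $(b,c,y,y')$.
Some point $q$ of the segment $yy'$ satisfies $|qb|=|qc|$.
The vertex $b$ lies in the wedge at $q$ spanned by $a$ and $c$.
If $qb$ meets $ac$, then \eqref{eq:quad} gives $|ab|+|qc|\le|ac|+|qb|$.
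Otherwise the ray from $q$ through $b$ meets $ac$ in a point $r$ beyond $b$, and
\[
 |qb|+|ba|\le|qr|+|ra|\le|qc|+|ca|.
\]
In both cases $|ab|\le|ac|$.
Symmetrically $|bc|\le|ac|$, and general position makes both inequalities strict.

\medskip
Now let $Y$ and $Z$ both be linked to $X$.
Call a pair in $X$ \emph{split} if its vertices are neither $Y$-twins nor $Z$-twins.

\medskip\noindent\textit{Claim 2:} The orders $<_Y$ and $<_Z$ agree on all split pairs or disagree on all of them.

\smallskip
If all three pairs of a triple are split, then by Claim~1 both orders have the same middle element.
So they agree on all three pairs or on none.
Given split pairs $uv$ and $u'v'$, the small size of twin classes lets us choose $s,t\in X$ that are split from each other and from $u,v,u',v'$.
The triples $uvs$, $ust$, $u'st$ and $u'v's$ lead from one pair to the other.

\medskip\noindent\textit{Claim 3:} One of the two twin relations contains the other.

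\smallskip
Reverse $<_Z$ if necessary so that the orders agree on split pairs.
Let $b$ be a vertex of the first class of $<_Y$ that is $<_Z$-minimal within this class.
Both twin relations are definable.
So if the claim fails, $b$ has a $Y$-twin $a$ that is not a $Z$-twin, and a $Z$-twin $c$ that is not a $Y$-twin.
The choice of $b$ gives $b<_Za$ and $b<_Yc$.
Hence $a<_Yc$ and $c<_Za$, a contradiction.

\medskip
By Claim~3, some cell $Y^*$ linked to $X$ has the finest twin relation.
Extend $<_{Y^*}$ to a linear order of $X$.
By Claim~2, this order extends $<_Y$ or its reverse for every $Y$ linked to $X$.
Do this for all cells.
A switch of a link involves no twins on either side.
So by Lemma~\ref{la:switch} the adjacency matrix of each link is monotone, up to reversing one of the two orders.
The matrix of $F$ is this matrix or its complement.
\end{proof}

\section{Clusters}\label{sec:clusters}

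The cells of a dense link need not be cliques, and they need not be separated.
A \emph{cluster} is the union of the cells in a connected component of the graph of dense links, provided that this component contains a link.
Every cell that is not a clique is densely linked to itself, so it lies in a cluster.

\subsection{The components of a cluster}

\begin{lemma}\label{la:type}
Any two cells of a cluster $U$ form a dense pair.
If a cell $Z$ has a sparse link to a cell of $U$, then it forms a sparse pair with every cell of $U$.
\end{lemma}

\begin{proof}
Let $\mathcal{U}$ be a set of pairwise dense cells, each linked to a member of $\mathcal{U}$.
Let $X,Y\in\mathcal{U}$ and let $Z$ be linked to $X$.
We show that $(Z,Y)$ has the same type as $(Z,X)$.
Both statements follow, the first one by starting from a dense link and adding one cell at a time.

Generically choose three triples $(x_i,x_i',z_i)$ and a pair $(y,y')$.
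Here $x_i\in X$ and $y\in Y$, the vertices $x_i'$ and $y'$ are $F$-neighbors of $x_i$ and $y$ in cells of $\mathcal{U}$, and $z_i\in Z$ is an $F$-neighbor of $x_i$.
Each of $x_1,x_2,x_3,y$ lies outside the ball around its primed partner, and this ball contains the other three.
So these four vertices form a convex quadrilateral, say with diagonals $x_1y$ and $x_2x_3$.
By Lemma~\ref{la:chord}, no unit ball cuts out a diagonal.
But if the two types differ, then $B(z_1)$ cuts out $\{x_1,y\}$ or $\{x_2,x_3\}$.
\end{proof}

For the rest of this section let $U$ be a cluster and $H=F[U]$.
By Lemma~\ref{la:type}, $H$ is the complement of $G[U]$.
It has no isolated vertices.
Two edges of $H$ \emph{touch} if they share an end or are joined by an edge of $H$.
By Corollary~\ref{cor:four}, edges of $H$ that do not touch must cross.

\begin{lemma}\label{la:disconnected}
The graph $H$ is disconnected.
\end{lemma}

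\begin{proof}
Suppose $H$ is connected.
Fix a link $(X,Y)$ in $U$, and let $D$ be the largest distance in $H$ between two vertices of $X$.
The directions of the edges of $H$ between $X$ and $Y$ are distinct points of the projective line.
Choose two such edges $e,e'$ so that each of the two closed arcs between their directions contains at least half of these points.
Let $w$ be a walk in $H$ of length at most $D+2$ that starts with $e$ and ends with $e'$.

Direct the edges of $w$ from the even positions to the odd positions, and let $u,u'$ be the resulting vectors of $e,e'$.
An edge $f$ of $H$ that touches no edge of $w$ crosses all of them.
Then the vertices of $w$ alternate between the two sides of the line through $f$.
So $u$ and $u'$ lie strictly on the same side of the direction of $f$.
The directions for which this fails form one of our two closed arcs.
Hence at least half of the edges between $X$ and $Y$ touch an edge of $w$.

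A single vertex is equal or $H$-adjacent to an end of at most a $4\eps$-fraction of these edges.
So $4\eps(D+3)\ge1/2$, which gives $D>1000$.

On the other hand, at least half of the vertices of $X$ are within distance $2$ of $w$ in $H$.
Cut $w$ into $20$ pieces of nearly equal length.
Then at least $|X|/40$ vertices of $X$ are pairwise within distance $r=D/20+6$.
So the definable relation $R\subseteq X\times X$ of having distance at most $r$ in $H$ has density at least $1/40$.
Let $x,x'\in X$, and apply Lemma~\ref{la:mixing} with $S=R(x')$ and $\eta=1/1600$.
Fewer than $|X|/40$ vertices have no $R$-neighbor in $R(x')$, so some vertex of $R(x)$ has one.
Thus $D\le3r$, which gives $D\le21$.
This is a contradiction.
\end{proof}

Every component of $H$ meets every cell of $U$.
By Lemma~\ref{la:mixing} there are more than $m$ components, and each contains less than a $1/m$-fraction of each cell.
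So a generic choice can also avoid a few given components.

Let $T$ be a component and $f$ an edge of another component.
All edges of $H[T]$ cross $f$.
Hence $H[T]$ is bipartite, and the line through $f$ separates its two parts.
We call these parts the \emph{sides} of $T$.
They are separated cliques of $G$.
The relations of lying on the same side and on opposite sides of one component are definable, by walks in $H$ of even and of odd length.

\begin{lemma}\label{la:cluster-iso}
Any two components of $H$ are isomorphic by an isomorphism that preserves every cell.
\end{lemma}

\begin{proof}
Let $T,T'$ be components with sides $P,Q$ and $P',Q'$, named so that $P$ and $P'$ both meet some fixed cell.
By definability and biregularity, $|X\cap P|=|X\cap P'|$ and $|X\cap Q|=|X\cap Q'|$ for every cell $X$.
Order the four sides as in Lemma~\ref{la:switch}.

Let $X,Y$ be cells that meet $P$ and $Q$, respectively.
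The adjacency matrices of $G$ on $(X\cap P)\times(Y\cap Q)$ and on $(X\cap P')\times(Y\cap Q')$ are monotone.
Their column sums and row profiles count vertices in definable relations to one or two given vertices.
By coherence these data depend only on $X$ and $Y$.
So both matrices are uniform with the same profile, and they are equal by Lemma~\ref{la:matrix}.
Hence the order-preserving bijections $X\cap P\to X\cap P'$ and $X\cap Q\to X\cap Q'$, taken over all cells $X$, form an isomorphism.
\end{proof}

\subsection{Clusters with a sparse link}

We now show that a single sparse link forces a cluster to consist of two separated cliques.
For a directed edge $e=(x,y)$ of $H$ let $u(e)=y-x$.
Let $e$ and $f$ lie in different components.
The sign of $\det(u(e),u(f))$ is determined by the half-plane of the line through $f$ that contains the tail of $e$, and the same holds with $e$ and $f$ exchanged.
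So this sign depends only on the two sides that contain the tails.
It changes when one of these sides is replaced by the opposite side.

Three directed edges $e_i=(x_i,y_i)$ from distinct components are \emph{alternating} if the three determinants $\det(u(e_i),u(e_{i+1}))$, with indices modulo $3$, have the same sign.
Equivalently, $0\in\conv\{u(e_1),u(e_2),u(e_3)\}$.
The six ends are in convex position, since the ball around the partner of an end contains exactly the other five.
The three edges cross pairwise, so they are the long diagonals of this hexagon.
For an alternating triple the cyclic order is therefore $x_1,y_2,x_3,y_1,x_2,y_3$.

\begin{lemma}\label{la:alternating}
Let $(x_i,y_i)$, $i=1,2,3$, be alternating.
Then there is no clique $\{z_1,z_2,z_3\}$, separated from $\{x_1,x_2,x_3\}$, such that $z_i\sim x_j$ holds exactly for $i=j$.
\end{lemma}

\begin{proof}
Suppose there is such a clique.
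By Lemma~\ref{la:switch}, the three lines $x_ix_j$ miss the triangle $z_1z_2z_3$.
So this triangle lies in one of the seven regions formed by the lines.
Let $\{i,j,k\}=\{1,2,3\}$.
The wedge at $x_i$ spanned by $x_j$ and $x_k$ is the union of the wedges spanned by $x_j,y_i$ and by $y_i,x_k$.
By Lemma~\ref{la:wedge} it does not contain $z_i$.
These three wedges cover four of the seven regions.
So the triangle lies in the cone opposite to one of the wedges.
Without loss of generality $x_3=0$, and $z_1,z_2$ lie in the interior of $\cone(-x_1,-x_2)$.
So does $t=-y_3$.

For $i=1,2$ let $a_i=x_i-y_3=x_i+t$.
Then $\|a_i\|\le1$ and $|a_ix_i|=\|t\|>1$.
By Lemma~\ref{la:wedge} with $(p,q,s,r)=(0,x_i,z_i,a_i)$ we have $a_i\notin\cone(x_i,z_i)$.
The vectors $z_i,a_i,t$ lie on the same side of the line $\R x_i$, and $a_i\in\cone(x_i,t)$.
So, turning away from $x_i$, we meet them in the order $z_i,a_i,t$.
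Since $x_1$ and $x_2$ lie on opposite sides of $\R t$, it follows that $\cone(z_1,z_2)$ contains $t$, $a_1$ and $a_2$.

The hexagon lies in the wedge at $y_3$ spanned by $x_1$ and $x_2$.
So $b=y_1-y_3$ lies in $\cone(a_1,a_2)$, and $\|b\|\le1$.
Lemma~\ref{la:sector} gives $a_1\sim b$, that is, $x_1\sim y_1$.
This is a contradiction.
\end{proof}

\begin{lemma}\label{la:narrow}
If a cell of the cluster $U$ has a sparse link, then $U$ is the union of two separated cliques, each of which is a union of cells.
\end{lemma}

\begin{proof}
Let $(X,Z)$ be a sparse link with $X\subseteq U$.
By Lemma~\ref{la:sparse}, $X$ and $Z$ are separated.

\medskip\noindent\textit{Claim 1:} The cell $X$ meets only one side of each component.

\smallskip
Otherwise, by definability, $X$ meets both sides of every component.
Generically choose three tuples $(x_i^+,x_i^-,z_i^+,z_i^-)$.
Here $x_i^+,x_i^-\in X$ lie on opposite sides of a component $T_i$, the three components are distinct, and $z_i^\pm\in Z$ is a neighbor of $x_i^\pm$.
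Exchanging $x_i^+$ with $x_i^-$ changes two of the three determinant signs.
So we can select one of them for each $i$ such that edges of $H$ leaving the selected vertices are alternating.
The corresponding vertices of $Z$ contradict Lemma~\ref{la:alternating}.

\medskip
Let $P$ be the union of the sides that meet $X$, and let $Q=U\setminus P$.
Both sets are cliques.
They are unions of cells, because $P$ consists of the vertices having a walk of even length to $X$ in $H$.
The cell $Z$ is a clique as well: if it lies in a cluster, the same argument applies to it.
From now on we direct all edges of $H$ from $P$ to $Q$.

\medskip\noindent\textit{Claim 2:} No three edges of $H$ are alternating.

\smallskip
Suppose $(x_i,y_i)$, $i=1,2,3$, are alternating.
As only the sides matter, we may assume $x_i\in X$.
Fix a neighbor $z_i\in Z$ of each $x_i$.
For each pair $x_i,x_j$ with a common neighbor in $Z$, fix one such neighbor $z_{ij}$.
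Generically choose $x_0\in X$ in a fourth component, together with an $H$-neighbor $y_0$ and a neighbor $z_0\in Z$.
The vector $x_0-y_0$ lies in the cone spanned by two of the three vectors $y_i-x_i$, say for $i=1,2$.
Then the edges with indices $0,1,2$ are alternating.

If $x_1$ and $x_2$ have no common neighbor in $Z$, then $z_0,z_1,z_2$ contradict Lemma~\ref{la:alternating}.
Otherwise $B(z_{12})$ contains $x_1$ and $x_2$.
By Lemma~\ref{la:type} and the generic choice, it contains neither $x_0$ nor $y_0$.
The segments $x_1x_2$ and $x_0y_0$ cross, and for $i=1,2$ the ball $B(y_i)$ contains $x_0$ and $y_0$ but not $x_i$.
This contradicts Lemma~\ref{la:chord}.

\medskip\noindent\textit{Claim 3:} The origin is not in the convex hull of the vectors $u(e)$, $e\in E(H)$.

\smallskip
By Carath\'eodory's theorem it suffices to consider three edges.
If they lie in distinct components, we use Claim~2.
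Otherwise at least two of them lie in one component $T$.
Let $f$ be the third edge if it is not in $T$, and any edge outside $T$ otherwise.
The vectors of all edges of $T$ lie strictly on one side of $\R u(f)$, and the claim follows.

\medskip
By Claim~3 there is a unit vector $h$ such that all vectors $u(e)$ lie strictly on one side of $\R h$.
We regard $h$ as horizontal and this side as the upper one.
As the vertical direction we take that of a line supporting $B(0)$ at $h$.
Then every vertical line that meets a ball $B(v)$ contains a point of $B(v)$ at the height of $v$.

Let $p\in P$ and let $q\in Q$ be a non-neighbor of $p$.
Then $q$ is higher than $p$, and $p\notin B(q)\supseteq\conv Q$.
So all points of $\conv Q$ on the vertical line through $p$ lie strictly above $p$.
Symmetrically, all points of $\conv P$ on the vertical line through a vertex of $Q$ lie strictly below that vertex.

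On the vertical lines that meet both hulls, subtract the height of the upper boundary of $\conv P$ from that of the lower boundary of $\conv Q$.
This function is piecewise linear.
At each breakpoint and at both ends of its domain, one of the two boundary points is a vertex, so the value there is positive.
Hence the function is positive everywhere, and $P$ and $Q$ are separated.
\end{proof}

\section{Global Structure}\label{sec:global}

\subsection{Decomposition}\label{sec:decomposition}

\begin{theorem}\label{thm:structure}
Let $G$ be a unit ball graph of a normed plane, with a quasirandom coherent configuration satisfying \eqref{eq:star}.
Let $\mathcal{B}$ be a bundle that contains more than one vertex.
Then $F$ has at least two components in $\mathcal{B}$, and any two of them are isomorphic by an isomorphism that preserves every cell.
\end{theorem}

\begin{proof}
If $\mathcal{B}$ has no link, it is a single cell and the components are its vertices.
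If $\mathcal{B}$ has links and all of them are dense, it is a cluster, and Lemmas~\ref{la:disconnected} and~\ref{la:cluster-iso} apply.

So suppose that $\mathcal{B}$ has a sparse link.
Then every cluster in $\mathcal{B}$ contains a cell with a sparse link.
By Lemmas~\ref{la:narrow} and~\ref{la:sparse}, all cells of $\mathcal{B}$ are cliques and the two cells of each link are separated.
Order the cells by Lemma~\ref{la:order}.
Give a link $(X,Y)$ the sign $-$ if the order of $Y$ is reversed to make its $F$-matrix monotone, and the sign $+$ otherwise.
By Lemma~\ref{la:matrix} this monotone matrix is block diagonal with $k(X,Y)\ge2$ identical connected blocks.
By Lemma~\ref{la:mixing} we have $k(X,Y)>m$.
Let $N$ be the minimum of these numbers, attained at a link $(X^0,Y^0)$.

Call a cell \emph{good} if it can be cut into $N$ intervals of equal size that form a definable partition.
The cell $X^0$ is good.
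Let $X$ be good and linked to $Y$.
The blocks of the link define another definable partition of $X$ into $k(X,Y)\ge N$ equal intervals.
The first of them is contained in the first of the $N$ intervals.
So the difference of the two equivalence relations is definable and has no pair starting at the first vertex, and hence it is empty.
Thus each of the $N$ intervals is a union of blocks.
The $F$-neighborhoods of these intervals cut $Y$ into $N$ equal intervals, which again form a definable partition.
So all cells of $\mathcal{B}$ are good.

Write $X_1<\dots<X_N$ for the intervals of a cell $X$.
A link $(X,Y)$ of sign $+$ joins $X_i$ only to $Y_i$, and a link of sign $-$ joins $X_i$ only to $Y_{N+1-i}$.
In both cases the ordered matrix between the two intervals does not depend on $i$.
Each interval $X^0_i$ lies within one component of $F$, and every component in $\mathcal{B}$ meets $X^0$.
For a permutation $\pi$ of $\{1,\dots,N\}$, let $\hat\pi$ map $X_i$ to $X_{\pi(i)}$ in an order-preserving way, for all $i$ and all cells $X$ of $\mathcal{B}$.

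Suppose first that the product of the signs along every closed walk of links is $+$.
After reversing the orders of some cells, all signs are $+$.
Then the components are the $N$ sets $\bigcup_XX_i$, and every $\hat\pi$ is an automorphism of $F$ on $\mathcal{B}$.

Otherwise the components meet $X^0$ in the sets $X^0_i\cup X^0_{N+1-i}$.
These sets have equal size by Lemma~\ref{la:mixing}, so $N$ is even.
The map $\hat\pi$ is an automorphism whenever $\pi$ commutes with $i\mapsto N+1-i$.
These automorphisms permute the $N/2\ge2$ components transitively.
\end{proof}

\subsection{The algorithm}

An \emph{instance} consists of two graphs $G,G'$, partitions $\mathcal{P},\mathcal{P}'$ of their vertex sets into cells, and a $\Gamma_d$-coset $C$ from $\mathcal{P}$ to $\mathcal{P}'$.
It is \emph{positive} if some isomorphism from $G$ to $G'$ induces an element of $C$.
We describe three operations that replace an instance by an equivalent one in polynomial time.
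If the coset ever becomes empty, the instance is negative and we stop.

\paragraph{Refining.}
Partition the pairs $(x,y)$ of vertices according to the cells of $x$ and $y$ and according to whether $x,y$ are equal, adjacent or neither.
Then run the $2$-dimensional Weisfeiler-Leman algorithm on both graphs.
Initially and in every round, each new class is identified by a signature over the previous cells or classes.
In a round, this signature records the previous class $R\ni(x,y)$ and, for all classes $S,T$, the number of $z$ with $(x,z)\in S$ and $(z,y)\in T$.

Each time we restrict $C$ to the bijections that map the signatures occurring in $G$ onto those occurring in $G'$, and we pass to the induced $\Gamma_d$-coset on the new classes.
This is possible by Proposition~\ref{prop:miller}.
An isomorphism that induces an element of the old coset induces an element of the new one.
The converse holds because the signatures record the previous classes.
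We end with two coherent configurations and a $\Gamma_d$-coset between their classes.
Its restriction to the diagonal classes gives an equivalent instance.

\paragraph{Splitting.}
This operation follows refining and applies if one of the configurations has a small component.

We first compute the projections $\Pi_W$ onto all isotypic components.
For a cell $X$, linear algebra gives a rational basis $Z_1,\dots,Z_k$ of the center of $\mathcal{A}_X$.
For some positive integer $t\le|X|^3+1$, the matrix $\sum_it^iZ_i$ acts on different components by different scalars.
Its eigenprojections are the matrices $\Pi_W$.
The entries of the projection for an eigenvalue $\lambda$ lie in $\mathbb{Q}(\lambda)$.
They can be computed and compared exactly in polynomial time, using polynomial factorization \cite{LLL82}.
We then treat them as labels, common to both graphs.

For a small component $W$ of a cell $X$, let $S_W$ be the set of distinct columns of $\Pi_W$.
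It spans $W$.
It has at least two elements, since the columns sum to zero and $\Pi_W\ne0$.
A \emph{congruence} $S_W\to S_{W'}$ is a bijection that preserves inner products, which are entries of the projections.
A congruence is determined by the images of a basis, so all congruences can be listed in time $n^{O(m^2)}$.
The congruences from $S_W$ to itself form a finite subgroup of the unitary group of $W$, which belongs to $\Gamma_d$.

The matrix $\Pi_W$ is a function on the classes, and this function determines $W$.
Use it, with the congruence type of $S_W$ added to its labels, as the signature of $W$.
Restrict the coset on the classes to the bijections that map these signatures onto those of $G'$.
Every remaining $\sigma$ then induces a bijection $W\mapsto W^\sigma$ between the small components.

Let $\Omega$ be the disjoint union of the set of cells and all sets $S_W$, and define $\Omega'$ likewise.
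Consider all bijections $\Omega\to\Omega'$ that act on the cells as some remaining $\sigma$ and map each $S_W$ to $S_{W^\sigma}$ by a congruence.
They form a $\Gamma_d$-coset, because $\Gamma_d$ is closed under direct products, extensions and quotients.
Generators are obtained by lifting the old generators and adding the congruences of the individual sets $S_W$.

Finally, give each vertex $x$ the signature consisting of its cell and of its column in $\Pi_W$ for every small component $W$ of that cell.
The new cells are the sets of vertices with equal signatures, and Proposition~\ref{prop:miller} gives the new coset.
An isomorphism that respects the classes also respects the projections and their columns, so the new instance is equivalent to the old one.
At least one cell has been split.

\paragraph{Pruning.}
This operation follows refining and applies if both configurations are quasirandom and satisfy \eqref{eq:star}.
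Compute the graphs $F$ and $F'$.
Restrict the coset on the cells to the bijections that preserve the type of every pair of cells and the number of components of $F$ meeting each cell.
Then keep one arbitrary component of $F$ in each bundle of $G$ and delete the others.
Do the same in $G'$.
Every cell stays non-empty, and we keep the coset.

To prove equivalence, let $\sigma$ belong to the restricted coset.
As $\sigma$ preserves types, a bijection that induces $\sigma$ is an isomorphism from $G$ to $G'$ exactly if it is one from $F$ to $F'$.
The same holds for the pruned graphs.
By Theorem~\ref{thm:structure}, $F$ is a disjoint union of cell-preserving copies of the components that we kept, and so is $F'$.
The numbers of copies are preserved by $\sigma$.
So an isomorphism between the pruned graphs that induces $\sigma$ extends copy by copy.
Conversely, an isomorphism from $F$ to $F'$ that induces $\sigma$ can be composed with a cell-preserving automorphism of $F'$ so that it maps kept components to kept components.

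\begin{theorem}\label{thm:main}
There is a deterministic polynomial time algorithm that decides whether two given colored graphs are isomorphic, provided that each of them is a unit ball graph of some normed plane.
\end{theorem}

\begin{proof}
We compare connected components, so let $G$ and $G'$ be connected.
Fix $v\in V(G)$.
For each $v'\in V(G')$ of the same color, give $v$ and $v'$ a common new color.
Take the color classes as cells, and let $C$ consist of the color-preserving bijection between them, if there is one.
The graphs are isomorphic if and only if one of these instances is positive.

To decide an instance we repeat the following round.
First we refine.
If there is a small component, we split, and otherwise we prune.
For the analysis only, fix realizations of $G$ and $G'$ in general position.
Until the first pruning, both graphs are connected and have a singleton cell.
At that moment all cells have diameter at most $2$ by Lemma~\ref{la:density}, and later cells are subsets of these.
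So \eqref{eq:star} holds whenever we prune.
Pruned graphs are induced subgraphs and keep their realizations.

Consider the number of vertices minus the number of cells, summed over both graphs.
Refining does not increase it, and splitting decreases it.
By Theorem~\ref{thm:structure}, pruning decreases it unless all cells are singletons.
So after at most $|V(G)|+|V(G')|$ rounds all cells are singletons.
The type of a pair of distinct singleton cells records whether the two vertices are adjacent.
Hence, after one more round, the instance is positive if and only if the coset is non-empty.
\end{proof}

\begin{corollary}
The Graph Isomorphism Problem for unit disk graphs, and more generally for intersection graphs of translates of any planar convex body, can be solved in polynomial time.
\end{corollary}

\section{Higher Dimensions}\label{sec:hard}

In the plane, a sequence of cliques joined by perfect matchings cannot permute its strands freely.
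A third dimension gives enough room to do so.

\begin{theorem}\label{thm:hard}
For every normed space of dimension at least three, the Graph Isomorphism Problem for its unit ball graphs is GI-complete.
\end{theorem}

\begin{proof}
Let $J$ be a non-empty graph.
After adding three universal vertices, we may assume that it has minimum degree at least $3$.
Let $\Delta$ be its maximum degree.
Let $I$ be the disjoint union of three copies of the vertex-edge incidence graph of $J$.
Denote its vertex side by $U_1$ and its edge side by $U_2$, and put $N=|E(I)|$ and $M=12N^2$.

The graph $G_J$ consists of the layers $U_1,L_0,\dots,L_{3M},U_2$, where each $L_t$ is a copy of $E(I)$.
Every layer is a clique.
The copies of an edge of $I$ in consecutive layers are adjacent.
Its copy in $L_0$ is adjacent to its end in $U_1$, and its copy in $L_{3M}$ is adjacent to its end in $U_2$.

A clique that meets two layers has at most $\Delta+1$ vertices, while each layer has at least $3\Delta$.
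So the layers are determined by the uncolored graph $G_J$.
Of the two end layers, $U_2$ is the one whose vertices have exactly two neighbors outside it.
Hence $G_J$ determines $J$ up to isomorphism, and $J\cong J'$ if and only if $G_J\cong G_{J'}$.

It remains to realize $G_J$, and we may do so in a three-dimensional subspace.
Let $u$ be an exposed point of the unit ball.
So there is a linear functional $\varphi$ with $\varphi(u)=1$ and $\varphi<1$ on the rest of the ball.
Let $W=\ker\varphi$, and for $0<\delta\le1/4$ let
\[
 S_\delta=\{w\in W\mid \|(1-\delta)u+w\|\le1\}.
\]
This is a planar convex body whose diameter tends to $0$ with $\delta$.
Fix $\delta$ such that the diameter is at most $1/(4M)$.
By John's ellipsoid theorem there are Euclidean coordinates on $W$ and a point $c$ such that $S_\delta-c$ contains the unit disk and lies in the concentric disk of radius $2$.
Vectors in $W$ of Euclidean length at most $4M$ then have norm at most $1/2$.
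Put $v=(1-\delta)u+c$.

Let $e_1$ be the first coordinate vector of $W$.
Consider the chord of the unit ball through $(1-\delta')u$ parallel to $e_1$.
Its length in the norm varies continuously from $0$ at $\delta'=0$ to at least $1/2$ at $\delta'=1/4$.
So one of these chords has Euclidean length $6N$.
Its midpoint $v'$ satisfies $\varphi(v')\ge3/4$, and $\|v'+\lambda e_1\|\le1$ if and only if $|\lambda|\le3N$.

Number the edges of $I$, and separately the vertices of $U_1$ and of $U_2$, starting from $1$.
For an edge $j$ with ends $i_1\in U_1$ and $i_2\in U_2$, let $\alpha_j=9Ni_1+3j$ and $\beta_j=9Ni_2+3j$.
Let $w_j(0),\dots,w_j(3M)\in W$ follow the polygonal path
\[
 (\alpha_j,0),\quad(\alpha_j,3j),\quad(\beta_j,3j),\quad(\beta_j,0),
\]
with $M$ equal steps on each of the three legs.
All coordinates lie in $[0,M]$, so each step has Euclidean length at most $1$.
For $j\ne j'$, the points $w_j(t)$ and $w_{j'}(t+1)$ differ by at least $3$ in some coordinate.

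Place the copy of $j$ in $L_t$ at $tv+w_j(t)$.
Place $i\in U_1$ at $9Nie_1-v'$, and place $i\in U_2$ at $3Mv+v'+9Nie_1$.
Each layer is a clique, because its differences lie in $W$ and have Euclidean length at most $2M$.
Non-consecutive layers differ by at least $3/2$ in $\varphi$, so no edge joins them.
By the choice of $v$, the edges between $L_t$ and $L_{t+1}$ form the required matching.
Finally, $|\alpha_j-9Ni|\le3N$ holds exactly for $i=i_1$, and $|\beta_j-9Ni|\le3N$ holds exactly for $i=i_2$.
So the edges at $U_1$ and $U_2$ are the required ones as well.
\end{proof}

\section{Discussion}\label{sec:discussion}

For unit ball graphs, the complexity of isomorphism testing is now determined by the dimension alone.
It is polynomial up to dimension two and GI-complete from dimension three on, whatever the norm.
The exponent in Theorem~\ref{thm:main} is an absolute constant, but it is very large because of the choice of $m$ and the use of Jordan's theorem.
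We do not obtain a better running time for unit square graphs.
A direct analysis of the cyclic symmetries might lead to a reasonable exponent.

Our proof uses group theory in the same essential way as \cite{Neu16}.
It leaves open whether the Weisfeiler-Leman algorithm of some fixed dimension identifies all unit square graphs or all unit disk graphs.
It also leaves open the case of squares or disks of varying size.
Both Lemma~\ref{la:chord} and the diameter bound in Lemma~\ref{la:density} depend on all objects having the same size.

\end{document}
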